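\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sumsets and primes: a density version of Ostmann's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given two large sets of integers $A,B\subseteq[-N,N]$ with $|A||B|\ge N/(\log N)^C$, we prove that $a+b$ is composite for almost all pairs $(a,b)\in A\times B$. In fact, almost all these sums have more than any prescribed number of prime factors.

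This gives a sharp stability theorem for Ostmann's inverse Goldbach problem: on $[0,x]$, the representation function of any nontrivial sumset is at $\ell^1$-distance at least $(1-o(1))\pi(x)$ from the indicator of the primes. We also show that no $o(x/\log x)$ modification of the primes is a sumset whose summands have counting functions with product $O(x/\log x)$. Finally, for every $k\ge1$, the products of $k$ primes form a totally irreducible set.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Sumsets and the primes}
A \emph{nontrivial sumset} is a set $A+B$ with $A,B\subseteq\N$ and $|A|,|B|\ge2$. Given an ideal $\mathcal I$ on $\N$, a set is \emph{$\mathcal I$-irreducible} if its symmetric difference with a nontrivial sumset never lies in $\mathcal I$. For the ideal of finite sets one says \emph{totally irreducible}. We write $S(x):=S\cap[0,x]$.

Typical sets have these properties. Wirsing \cite{Wi} showed that almost every set is totally irreducible. Bienvenu and Leonetti \cite{BL} showed that irreducibility modulo sets of density zero is typical in both measure and category.

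For specific sets, the central problem has been Ostmann's conjecture \cite{Os} that the set $\PP$ of primes is totally irreducible. In a hypothetical decomposition both summands have about $\sqrt x$ elements up to $x$, see \cite{El,EH,Le}. This is exactly where the large sieve stops giving information, cf.\ \cite{GH}. A recent preprint of OpenAI \cite{OA} proves the conjecture. Its proof uses both that every large prime is a sum and that no large composite number is.

The natural ideal for the primes is
$$
\mathcal I_\PP:=\{S\subseteq\N:\ |S(x)|=o(\pi(x))\},
$$
and a conjecture of Hu and Yip \cite[Section 9]{HY} predicts that $\PP$ is $\mathcal I_\PP$-irreducible. We prove the version of this statement in which sums are counted with multiplicity.

\subsection{Analytic framework}
Put $e(t):=e^{2\pi it}$. Let $\omega(n)$ be the number of distinct prime factors of $n$, with $\omega(0):=\infty$, and let $\chi_m$ be the Jacobi symbol modulo $m$. Norms and Fourier coefficients on $\Z/m\Z$ refer to the uniform probability measure.

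A \emph{test} is a finite sum over squarefree \emph{moduli} $m$,
$$
F=\sum_m f_m,\qquad f_m(x)=m^{-3/2}\sum_{y\bmod m}g_m(y)e(xy/m),
$$
where $g_m$ vanishes off the units. We put $\|F\|^2:=\sum_m\|g_m\|_2^2/m^2$. A fraction inside $g_m$ is read modulo $m$, and the value is $0$ if its denominator is not invertible. A product of tests on disjoint sets of primes is a test, with $g_{mn}(y)=g_m(y/n)g_n(y/m)$.

If the moduli are at most $Q$ and are coprime to the difference of an arithmetic progression $I$, the large sieve gives
\begin{equation}\label{eq:LS}
\sum_{x\in I}|F(x)|^2\le(|I|+Q^2)\|F\|^2 .
\end{equation}

For a probability measure $\mu$ on $\Z$, let $\rho_m(x):=m\,\mu(x+m\Z)$, and let $\rho_m^*$ be the part of $\rho_m$ whose frequencies have exact denominator $m$. Two independent samples are congruent modulo $m$ with probability
\begin{equation}\label{eq:coll}
c_\mu(m)=\frac{\|\rho_m\|_2^2}{m}=\frac1m\sum_{d\mid m}\|\rho_d^*\|_2^2 .
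\end{equation}
We write $c_A$ when $\mu$ is uniform on $A$.

We use the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{TV}, the inequalities of Hoeffding and Erd\H os--Tur\'an, Weil's bound for character sums, and the following four results.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:S} (Sanders \cite[Theorem 1.1]{Sa}.) If $S\subseteq\Z$ is finite and $|S+S|\le K|S|$, then $2S-2S$ contains a proper generalized progression of dimension $O(\log^62K)$ and size at least $|S|\exp(-O(\log^72K))$.
\item\label{F:B} (Bonami \cite{Bo}.) For independent uniform signs $\xi_p$ and real $a_s$ indexed by squarefree integers,
$\E(\sum_sa_s\prod_{p\mid s}\xi_p)^{2h}\le(\sum_s(2h)^{\omega(s)}a_s^2)^h$.
\item\label{F:W} (Weyl.) If $I$ is an interval of length at most $Y$ and $|\sum_{n\in I}e(\theta n^2+\theta'n)|\ge\eta Y$, then $\|v\theta\|\ll\eta^{-O(1)}Y^{-2}$ for some integer $1\le v\ll\eta^{-O(1)}$.
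\item\label{F:P} (Landau--Page and Siegel, see \cite[Chapter 11]{MV}.) With at most one exception, the nonprincipal real primitive characters of conductor at most $Q$ satisfy $\sum_{y<p\le z}\chi(p)/p=O(1)$ for all $z>y\ge Q$. As $Q\to\infty$, the exceptional conductor exceeds every fixed power of $\log Q$.
\end{enumerate}

\section{Main results}

Our starting point is the main theorem of \cite{OA}.

\begin{thm}\label{thm:OA}
The set $\PP$ is totally irreducible.
\end{thm}

The reason for it turns out to be statistical. Two large sets with enough pairs to cover the primes spend almost all their pairs on composite numbers.

\begin{thm}\label{thm:main}
For all $C,\delta>0$ and $k\ge1$ there is $K_0$ with the following property. If $A,B\subseteq[-N,N]\cap\Z$ satisfy
$$
|A|,|B|\ge K_0\qquad\text{and}\qquad|A||B|\ge\frac N{(\log N)^C},
$$
then $\omega(a+b)\le k$ for at most $\delta|A||B|$ pairs $(a,b)\in A\times B$.
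\end{thm}

The constant $K_0$ is ineffective. It cannot be dispensed with: by averaging, for each $h$ there are sets with $|B|=h$, $|A|\gg_hN/(\log N)^h$ and $A+B\subseteq\PP$.

For comparison, Balog, Rivat and S\'ark\"ozy \cite{BRS} bound the number of pairs with prime sum by $O(N\sqrt{|A||B|}/\log N)$. This is nontrivial only when $|A||B|\gg N^2/(\log N)^2$. When \emph{all} sums are prime, the large sieve gives $|A||B|\ll N$, see \cite{PSS}.

As a consequence, no sumset counted with multiplicity approximates the primes better than the empty set does.

\begin{thm}\label{thm:l1}
Let $A,B\subseteq\N$ with $|A|,|B|\ge2$, and let $r(n)$ be the number of pairs $(a,b)\in A\times B$ with $a+b=n$. Then
$$
\liminf_{x\to\infty}\frac1{\pi(x)}\sum_{n\le x}|r(n)-\mathbf 1_\PP(n)|\ge1 .
$$
\end{thm}

The constant $1$ is attained by finite sets. Theorem \ref{thm:main} also gives the following two statements, each of which contains Theorem \ref{thm:OA}.

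\begin{cor}\label{cor:ideal}
If $|A|,|B|\ge2$ and $(A+B)\bigtriangleup\PP\in\mathcal I_\PP$, then $|A(x)||B(x)|/\pi(x)\to\infty$, and all but a proportion $o(1)$ of the pairs in $A(x)\times B(x)$ have composite sum.
\end{cor}

\begin{cor}\label{cor:almost}
Let $\omega$ be bounded on $S\subseteq\N$, and let $|S(x)|\ge x/(\log x)^C$ for arbitrarily large $x$. Then no finite modification of $S$ is a sum of two infinite subsets of $\N$. Moreover, for each $k\ge1$, the set of products of exactly $k$ primes and the set of products of at most $k$ primes are totally irreducible.
\end{cor}

We do not settle the conjecture of Hu and Yip itself. By Corollary \ref{cor:ideal}, the $\mathcal I_\PP$-irreducibility of $\PP$ reduces to the following.

\begin{question}
Can a sumset contain almost all primes while almost all of its representations fall on a set of composite numbers belonging to $\mathcal I_\PP$?
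\end{question}

The proof uses no statement from \cite{OA}, but it takes two mechanisms from that paper. The first is the iterated Cauchy--Schwarz transfer, with its shared moduli, its size-balancing moduli and its gain from rearranging many prime factors (Lemma \ref{lem:moment} and Proposition \ref{prop:tree}). The second is the amplified moment which gives quadratic characters a common rational centre (Proposition \ref{prop:quadratic}).

What is new is the following. The sets $A$ and $-B$ need not avoid each other modulo any prime, and Lemmas \ref{lem:crude}--\ref{lem:refined} extract usable biases from a small proportion of the pairs. There is no covering hypothesis, and its role is taken by Lemma \ref{lem:energy} and the first step of Lemma \ref{lem:moment}. Lastly, fresh shared moduli at every transfer remove the need to treat characters of higher order separately.

The next section contains all the proofs.

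\section{Proofs}

Suppose that Theorem \ref{thm:main} fails for some $C,\delta,k$; implied constants may depend on these. Replacing $B$ by $-B$, we get a sequence of pairs $A,B\subseteq[-N,N]$ with $|A|,|B|\to\infty$ and $|A||B|\gg N/(\log N)^C$, having at least $\delta|A||B|$ \emph{edges}, that is, pairs with $\omega(a-b)\le k$. Asymptotic notation refers to this sequence.

Repeatedly delete the elements of $A$ on fewer than $\delta|B|/4$ edges and those of $B$ on fewer than $\delta|A|/4$ edges, where $|A|$ and $|B|$ are the original sizes. Half of the edges survive. Renaming $\delta$, we may assume that every $a\in A$ lies on at least $\delta|B|$ edges and every $b\in B$ on at least $\delta|A|$ edges. We shall later delete a proportion $o(1)$ of both sets, after which this holds with $\delta/2$. Everything proved for $A$ holds symmetrically for $B$.

Put
$$
X:=\log N,\qquad L:=\log X,\qquad H:=e^{\sqrt L},\qquad E(\theta):=\exp(X^\theta),\qquad\alpha:=10^{-3}.
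$$
A quantity is \emph{tame} if it is at most $\exp(X^{o(1)})$. It is \emph{negligible} if it is at most $1/E(c)$ in absolute value for some fixed $c>0$. The \emph{mass} of a set of integers is the sum of their reciprocals.

A \emph{sieve test} is a test whose moduli have one or two prime factors, with
\begin{equation}\label{eq:sieve}
f_m(x)=\E_{b\in B}\,\gamma_m(b)\prod_{p\mid m}\Big(\mathbf 1_{p\mid x-b}-\frac1p\Big),\qquad\gamma_m(b)\in[-1,1].
\end{equation}
Here $g_m(y)=\sqrt m\,\E_b\gamma_m(b)e(-by/m)$ on the units, so $\|g_m\|_2^2\le\|\gamma_m\|_\infty^2\,m\,c_B(m)$.

\begin{lem}\label{lem:crude}
On every finite set of primes whose mass exceeds a suitable constant, there is a sieve test which is at least $\delta/8$ on $A$. Moreover, $|A|,|B|\ge N^c$ for some fixed $c>0$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the mass. The function $\nu(n):=(1-\Lambda^{-1}\sum_p\mathbf 1_{p\mid n})^2$ has mean at most $1/\Lambda$, and $\nu(a-b)\ge1/2$ on edges. Subtracting the mean from $\E_b\nu(x-b)$ gives the required test $\Theta$, with $|\gamma_m|\le2/\Lambda^2$. A nonzero difference has $O(X)$ prime factors. So, if the primes exceed $e^\sigma$, then $\|\Theta\|^2\le1/|B|+X^3e^{-\sigma}$.

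Take a large constant $\kappa$, and put $\sigma_i:=\kappa^{-i}X/10$ for $1\le i\le I:=\lfloor L/(3\log\kappa)\rfloor$. Multiply the tests for the ranges $\sigma_i\le\log p<\kappa\sigma_i$. The moduli of the product are at most $N^{2/5}$, so \eqref{eq:LS} gives
$$
|A|\le3N\prod_{i\le I}\frac{64}{\delta^2}\Big(\frac1{|B|}+X^3e^{-\sigma_i}\Big).
$$
Every factor is $o(1)$, and $I\gg L$. If $|B|\le e^{\sigma_1/2}$, the first factor is $O(1/|B|)$, which contradicts $|A||B|\gg N/X^C$.
\end{proof}

We need tests of prescribed size. Given a large $\kappa$, a \emph{window} is a set $\cS$ which is either $[y,\kappa y]\cap\Z$ (a \emph{full} window) or
$$
\{s\in[y,\kappa y]\cap\Z:\ hs/y\bmod1\in[0.15,0.2]\},
$$
for integers $y$ and $0<|h|\le y/100$. The primes of the window are those with $\lfloor\log p\rfloor\in\cS$. They have mass $\gg\log\kappa$.

Let $\kappa,\kappa'\le L^{O(1)}$ with $\kappa'\ge L$. A \emph{system} assigns to each window $\cS$ with $[y,\kappa y]\subseteq[X^\alpha,X/\kappa']$ a sieve test $\Theta_\cS$ which is at least $\delta/8$ on $A$, and which uses only primes of $\cS$ with $p\,c_B(p)\le X^4$. A \emph{piece of size $y$} is the part of some $\Theta_\cS$ with $\lfloor\log m\rfloor=y$. There are $O(X^3)$ pieces.

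All these primes are $N^{o(1)}$, while $|B|\ge N^c$. Hence $\sum_pc_B(p)\ll X$ and $\sum_mc_B(m)\ll X^2$. In particular, the primes with $p\,c_B(p)>X^4$ have mass $o(1)$, so Lemma \ref{lem:crude} provides a system with $\kappa=O(1)$ and $\kappa'=L$.

In any system, a class modulo $p$ holds a proportion at most $X^2p^{-1/2}$ of $B$. Therefore \eqref{eq:sieve} gives, for $|x|\le N$,
\begin{equation}\label{eq:infl}
\sum_m|f_m(x)|\le X^3\qquad\text{and}\qquad\sum_{m:\,p\mid m}|f_m(x)|\le p^{-1/3}.
\end{equation}

\begin{lem}\label{lem:colour}
Given a system and $n\le X^2$, the primes can be coloured with $n$ colours so that the following holds for all but a negligible proportion of the $a\in A$. For every test or piece $F$ of the system and every colour, the \emph{coloured copy}
$$
F':=\sum_{m\text{ of that colour}}n^{\omega(m)}f_m
$$
differs negligibly from $F$ at $a$.
\end{lem}

\begin{proof}
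Colour uniformly at random. Then $F'(a)$ has mean $F(a)$ and variance at most $n^2\sum_p(\sum_{p\mid m}|f_m(a)|)^2$, which is negligible by \eqref{eq:infl}. Apply the inequalities of Chebyshev and Markov.
\end{proof}

\begin{lem}\label{lem:tune}
Given a system, there is an integer $n_0\le L^{O(1)}$ with the following property. For all $a\in A$ and $Y\in[X^{2\alpha},X]$, there is a list of at most $n_0$ pieces $F$, each with $|F(a)|\ge X^{-2}$, whose sizes have sum in $[Y-n_0,Y]$. Their primes satisfy $\log p\ge Y/n_0$.
\end{lem}

\begin{proof}
Call $y$ \emph{available} if some piece of size $y$ has $|F(a)|\ge X^{-2}$. Each window $\cS$ yields an available size in $\cS\cup(\cS+\cS+\{0,1\})$. Let $y_0$ come from the full window starting at $\sigma:=\lfloor Y/(L^7\kappa^2\kappa')\rfloor$. Put $y_1:=1$, $\eta:=1/(100L)$ and
$$
\mathcal B_n(\rho):=\{h\in\Z/y_0\Z:\ \|hy_i/y_0\|\le\rho\text{ for }1\le i\le n\}.
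$$

Suppose that $\mathcal B_n(\eta)$ contains some $h\ne0$. The window with parameters $y_0,h$ yields an available $y_{n+1}\le9\kappa^2\sigma$ with $\|hy_{n+1}/y_0\|\ge0.15$. For $\rho\le0.05$, the sets $\mathcal B_{n+1}(\rho)$ and $h+\mathcal B_{n+1}(\rho)$ are disjoint subsets of $\mathcal B_n(\rho+\eta)$. Since $y_0\le e^L$, the process must stop at some $n\le2L$, with $\mathcal B_n(\eta)=\{0\}$.

Let $k_1,\dots,k_n$ be independent binomial variables with parameters $\lceil L^4\rceil$ and $1/2$. Every nontrivial Fourier coefficient of the law of $\sum k_iy_i$ modulo $y_0$ has absolute value at most $(\cos\pi\eta)^{L^4}<1/y_0$. So this sum takes the value $\lfloor Y\rfloor$ modulo $y_0$, and it is always smaller than $Y$. Complete it with copies of $y_0$ and omit the term $k_1y_1$.
\end{proof}

\begin{lem}\label{lem:apriori}
After deleting a proportion $o(1)$ of $A$ and $B$, there is an integer $\ell_0$ with $L\le\ell_0\le L^{O(1)}$ such that
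$$
|A|,|B|\ge e^{-\ell_0}\sqrt N\qquad\text{and}\qquad\sum_{\substack{M\le N^{1/4}\\ M\text{ squarefree}}}\big(c_A(M)+c_B(M)\big)\le e^{\ell_0}.
$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:colour} with $\lceil X\rceil$ groups of $n_0$ colours, and delete the exceptional elements. Let $0\le y\le X/4$, and let $F$ be a test whose moduli are below $e^{y+1}$ and avoid one group.

For each list given by Lemma \ref{lem:tune} with $Y=X/2-y$, multiply $F$ by copies of its pieces in distinct colours of that group. A coloured piece of size $y'$ has squared norm at most $X^{O(1)}e^{-y'}$. Applying \eqref{eq:LS} and summing over the $X^{O(n_0)}$ lists, we get
$$
\sum_{a\in A}|F(a)|^2\le X^{O(n_0)}\sqrt N\,e^y\|F\|^2 .
$$
With $F=1$ this gives $|A|,|B|\le X^{O(n_0)}\sqrt N$, and hence the lower bounds.

Now take $F=\sum\rho_M^*$ for the uniform measure on $A$, summed over the squarefree $M\in[e^y,e^{y+1})$ avoiding a given group. Its mean on $A$ is $\|F\|^2$, so $\|F\|^2\le X^{O(n_0)}e^y$. Every $M\le N^{1/4}$ has fewer than $X$ prime factors, and so avoids some group. We conclude by \eqref{eq:coll}.
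\end{proof}

With these bounds we can build a better system, to be used from then on.

\begin{lem}\label{lem:refined}
After deleting a proportion $o(1)$ of $A$, there is a system in which every modulus $m$ satisfies:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $m\,c_A(m)\le5H$ and $\|g_m\|_2^2\le5H$;
\item $\|\widehat{\chi g_m}\|_\infty\le1/E(\alpha/3)$ for every real character $\chi\ne\chi_m$ modulo $m$, including the principal one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be the average of the uniform measures on $A$ and $B$, and put $c:=c_\mu$. Then $c\le c_A+c_B$ and $c_A,c_B\le4c$. We take $\kappa':=2\ell_0^3$ and consider only primes in $[E(\alpha),N^{1/\ell_0^3}]$. Let $x,x'$ be independent with law $\mu$, and let $\omega_0$ count these primes dividing $x-x'$. Put $h:=\lceil5\log_2\ell_0\rceil$. Lemma \ref{lem:apriori} gives $\E\binom{\omega_0}{\ell_0}\le e^{\ell_0}$. Hence
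\begin{equation}\label{eq:omega}
\E\big[\omega_0^{h+1}\mathbf 1_{\omega_0>10\ell_0}\big]=o(1)\qquad\text{and}\qquad\E\,\omega_0^2\ll\ell_0^2 .
\end{equation}

Call a class modulo $p$ \emph{light} if its measure is at most $H^{1/4}/p$. Write $p\sim q$ if $|\log(p/q)|\le X^{\alpha/2}$ or $pq\,c(pq)>H$. Discard the primes with $p\,c(p)>H$ or $\sum_{q\sim p}1/q>H^{-1/2}$. By \eqref{eq:omega}, the discarded primes have mass $o(1)$, and
\begin{equation}\label{eq:light}
\sum_p\frac1p\Pr(x\text{ is not light modulo }p)\le H^{-1/4}\sum_pc(p)=o(1).
\end{equation}
Let $z_p(x,x')$ indicate that $x$ and $x'$ lie in the same light class modulo $p$, and put $z_m:=\prod_{p\mid m}z_p$.

\medskip
\emph{Large clusters are rare.} Let $\mathcal C$ be the set of products of $h+1$ distinct primes which are connected under $\sim$. Put $Z_m(x):=\E_{x'}z_m(x,x')$ and $\Xi:=\sum_{m\in\mathcal C}\E_\mu Z_m$, and note that $\E_\mu Z_m=m\|Z_m\|_2^2$. We claim that $\Xi\le20\ell_0$.

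Let $M$ run over the products of $\ell_0$ members $m_i$ of $\mathcal C$ such that no prime of one is related to a prime of another. Each $M$ determines its factors. By Cauchy--Schwarz and Lemma \ref{lem:apriori},
\begin{equation}\label{eq:cluster}
\sum_M\E_\mu\prod_iZ_{m_i}\le\sum_Mc(M)^{1/2}\prod_i\big(m_i\|Z_{m_i}\|_2^2\big)^{1/2}\le\Big(\frac{e^{\ell_0}\Xi^{\ell_0}}{\ell_0!}\Big)^{1/2}.
\end{equation}

For a lower bound, define $Z'_m\le Z_m$ by inserting the condition $\omega_0\le10\ell_0$. By \eqref{eq:omega}, $\sum_m\E_\mu Z'_m\ge\Xi-1$. For fixed $m$ and $x$, the sum of $Z'_{m'}(x)$ over the $m'$ having a prime related to one of $m$ is at most $(10\ell_0)^h(h+1)H^{-1/4}\le1$. Choosing the $m_i$ one at a time and using Jensen's inequality, we see that the left side of \eqref{eq:cluster} is at least $(\Xi-1-\ell_0)_+^{\ell_0}/\ell_0!$. The claim follows.

Call $(x,x')$ \emph{crowded} if some $p$ with $z_p=1$ is related to more than $2h$ other primes $q$ with $z_q=1$. Then $z_m=1$ for at least $2^h$ members of $\mathcal C$, so this event has probability $O(\ell_0^{-4})$. By \eqref{eq:omega}, after deleting $o(|A|)$ elements we have $\E_{b\in B}(1+\omega_0)\mathbf 1_{(a,b)\text{ crowded}}=o(1)$, uniformly in $a\in A$.

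\medskip
\emph{The tests.} Let the remaining primes of a window have mass $\Lambda$. Put $z:=\sum_pz_p$ and
$$
\nu:=1-\frac{2z}\Lambda+\frac1{\Lambda^2}\Big((2h+1)z+\sum_{p\not\sim q}z_pz_q\Big),
$$
where the last sum is over ordered pairs. Always $\nu\ge-\omega_0$. On uncrowded pairs $\nu\ge(1-z/\Lambda)^2$. Hence $\E_b\nu(a,b)\ge\delta/4-o(1)$ on $A$.

By \eqref{eq:light}, the mean in $x$ of $\E_b\nu(x,b)$ is at most $(2h+3)/\Lambda$. For a suitable $\kappa\le L^{O(1)}$ this is below $\delta/16$. Subtracting it leaves a sieve test which is at least $\delta/8$ on $A$ and satisfies (i). In this test, $\gamma_m(b)=0$ unless $b$ is light modulo every $p\mid m$.

Finally, evaluating the Gauss sums gives
$$
|\widehat{\chi g_m}(-t)|\le\E_b|\gamma_m(b)|\prod_p\big(\sqrt p\,\mathbf 1_{p\mid b-t}+p^{-1/2}\big),
$$
where the product is over the $p\mid m$ at which $\chi$ is principal. If there is one such prime, lightness bounds this by $O(Hp^{-1/2})$. If there are two, $p<q$, it gives $O(H\sqrt{p/q})$, and here $p\not\sim q$. This proves (ii).
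\end{proof}

Put $\eps:=1/E(\alpha/4)$. For a modulus $m$ of this system we have
$$
mf_m(x)=\sum_{t\bmod m}\beta_{m,t}\,\chi_m(x-t),\qquad\beta_{m,t}:=\E_x\,mf_m(x)\chi_m(x-t),
$$
and $\sum_t\beta_{m,t}^2=\|g_m\|_2^2\le5H$. Write $\Theta_\cS=\Theta_\cS^{\rm str}+\Theta_\cS^{\rm un}$, where the first part collects the terms with $|\beta_{m,t}|\ge\eps$. For these terms $\sum_t|\beta_{m,t}|\le5H/\eps$.

Both parts have $\|g_m\|_2^2\le5H$, and
\begin{equation}\label{eq:unif}
\|\widehat{\chi g_m^{\rm un}}\|_\infty\le4\eps\quad\text{for every real character }\chi\bmod m .
\end{equation}
For $\chi=\chi_m$, this holds because the Fourier coefficients of the indicator of the units have absolute sum at most $4$. For the other $\chi$, use (ii) and the Gauss sum bound for $\chi\chi_m$.

\begin{lem}\label{lem:energy}
If $A'\subseteq A$ and $|A'|\ge N^{1/3}$, then $a_1+a_2=a_3+a_4$ has at most $|A'|^3/E(41\alpha)$ solutions in $A'$.
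\end{lem}

\begin{proof}
Otherwise, the Balog--Szemer\'edi--Gowers theorem gives $S\subseteq A'$ with $|S|\ge N^{1/4}$ and $|S+S|\le K|S|$, where $K=E(41\alpha)^{O(1)}$. By \ref{F:S}, $2S-2S$ contains an arithmetic progression $I$ with $|I|\ge E(0.7)$. By Pl\"unnecke's inequality $|S+I|\le K^5|S|$, so some translate $I'$ of $-I$ contains at least $|I|/K^5$ elements of $A$.

Take the test of the full window starting at $\lceil X^{1/2}\rceil$, and drop the moduli which are not coprime to the difference of $I$. By \eqref{eq:infl}, it is still $\gg1$ on $A$. Now \eqref{eq:LS} gives $|A\cap I'|\ll X|I|/E(1/2)$, a contradiction.
\end{proof}

We next show that tests satisfying \eqref{eq:unif} cannot account for the bias of $A$. With $n_0$ attached to the new system, put
$$
\ell:=n_0\ell_0\lceil L\rceil^3,\qquad\lambda:=\ell L^{0.6},\qquad\Delta:=\ell L^{0.7},\qquad j:=\lfloor L^{0.8}\rfloor,\qquad K:=E(40\alpha).
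$$

A \emph{configuration} consists of a \emph{giant} test, a \emph{bulk} test, and tests $U_i,D_i$ for $2\le i\le j$. They use pairwise disjoint sets of primes, all at least $E(\alpha)$, and satisfy $\|g_m\|_2\le1$. The moduli of each test lie in a dyadic interval, starting at $P$, $e^\beta$, $e^{\upsilon_i}$ and $e^{\sigma_i}$ respectively. Moduli other than giants are called \emph{small}. We require the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Small moduli are at most $E(30\alpha+o(1))$. A bulk modulus has between $\ell$ and $2\ell$ prime factors, all at least $E(30\alpha)$. A $U_i$-modulus has at most $2n_0$ prime factors.
\item A $D_i$-modulus $d$ has $\omega(d)\le2$ and $d\le E(21\alpha)$, and $g_d$ satisfies \eqref{eq:unif}.
\item We have $\log P+\beta+\sum_i(\upsilon_i+\sigma_i)=X/2+5\lambda+O(\ell)$ and, for each $i$,
$$
\beta+\sum_{h>i}(\upsilon_h+\sigma_h)+\frac12\sum_{h<i}\sigma_h-\upsilon_i=\Delta+O(\ell).
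$$
\item Each giant factors as $q=mm'$ over two fixed disjoint sets of primes exceeding $E(1/2)$, with $\omega(m)\le2$ and $m\le N^{1/10}$. Moreover $g_q(y)=g_m(y/m')g_{m'}(y/m)$, where both factors have norm at most $1$ and $\|g_m\|_\infty\le\sqrt m/K$.
\end{enumerate}

A \emph{list of level $i$}, for $1\le i\le j$, consists of two giants and of pairwise coprime small moduli placed on a complete binary tree of height $i$. Each leaf carries a bulk modulus and, for every $h>i$, a $U_h$-modulus and a $D_h$-modulus; these are \emph{active}. Each node of height $h\in[2,i]$ carries $2^{h-1}$ $D_h$-moduli; these are \emph{passive}.

Let $M$ be the product of the list. For an entry $m$ and an integer $t$, abbreviate $g_m[t]:=g_m(t/(M/m))$. Depending on its position in the list, we allow $g_m$ to be multiplied by a unimodular constant or replaced by $\overline{g_m(-y)}$. This affects none of the hypotheses.

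Fix an integer $0<|s_1|\le e^{11\lambda}$ and put $T_i:=\exp(2^{i+1}\Delta)$. Frequencies of level $i$ range over $0<|t|\le T_i$. They are tame, and hence coprime to all moduli.

We define weights $W_i(\text{list},t)$, in which the giants may be \emph{any} integers in $[P,2P)$. Put $W_1:=\mathbf 1_{t=s_1}$. For $i\ge2$, let $q,q'$ be the giants and let $\mathbf d$ be the tuple at the root. Let $n$ be $q$ times the moduli of the left subtree, and let $n'$ be $q'$ times those of the right subtree. Given frequencies $s,s'$ of level $i-1$ and a tuple $\mathbf u$ of $2^{i-1}$ pairwise coprime $U_i$-moduli with product $u$, define the \emph{pivot}
\begin{equation}\label{eq:pivot}
p:=\frac{sn'-s'n}{tu}.
\end{equation}
If $p$ is an integer in $[P,2P)$, place $\mathbf u$ and $\mathbf d$ on the leaves of both subtrees. This gives a left list with giants $p,q$ and a right list with giants $p,q'$. Summing over such choices, put
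\begin{equation}\label{eq:W}
W_i:=\mathbf 1_{(qq',t)=1}\sum_{\mathbf u,s,s'}\Big(W_{i-1}(\cdot,s)\prod_{d\in\mathbf d}g_d[s]\Big)_{\rm left}\ \overline{\Big(W_{i-1}(\cdot,s')\prod_{d\in\mathbf d}g_d[s']\Big)_{\rm right}}.
\end{equation}

Let $G_i$ be the product of $g_m[t]$ over the active moduli other than the $U_{i+1}$-moduli. Let $V_i:=\sum_{\mathbf b}G_iW_i$, summed over the tuples $\mathbf b$ of bulk moduli with a given product $b$.

\begin{lem}\label{lem:moment}
For $1\le i\le j$,
$$
\mathcal N_i:=\sum\frac1M\sum_t|g_q[t]|^2|V_i|^2\le\exp(O(2^i\lambda)).
$$
The outer sum is over all integers $p\in[P,2P)$ as first giant, the giant moduli $q$ as second giant, the product $b$, and the other small moduli.
\end{lem}

\begin{proof}
Unfolding \eqref{eq:W} writes $W_i$ as a sum over \emph{histories}, that is, choices of a frequency at every node of positive height and of a tuple $\mathbf u$ at every node of height at least $2$. In a history, each pivot is a linear form in $(p,q)$.

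For a pair of histories, let $R$ be the absolute value of the product of all their frequencies. Both $R$ and the number of choices of frequencies are tame. The corresponding term of $|V_i|^2$, as a function of $(p,q)$, is the indicator of a convex polygon times a periodic function. The period, the supremum and the number of terms are all at most $E(31\alpha)$.

\medskip
\emph{Removing the giant weight.} Fix $t$ and the small moduli, with product $c$. The function $w_q(p):=|g_q(t/pc)|^2$ has mean at most $1$ modulo $q$. Write $q=mm'$ as in (d), and put $w_m(y):=|g_m(1/y)|^2$. By the Chinese remainder theorem and Parseval's identity,
$$
|\widehat{w_q}(\xi)|\le\Big|\widehat{w_m}\Big(\frac{\xi t}{cm'^2}\Big)\Big|,\qquad\sum_{\xi\bmod m}|\widehat{w_m}(\xi)|^2=\|g_m\|_4^4\le\frac m{K^2}.
$$
For fixed $m$, the variable $m'$ lies in an interval longer than $m$, and squaring is at most four-to-one on the units modulo $m$. So $P^{-1}\sum_q|\widehat{w_q}(\xi)|\ll X/K$ for every nonzero rational $\xi$ with numerator and denominator at most $K$.

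Apply the Erd\H os--Tur\'an inequality with $\lfloor\sqrt K\rfloor$ frequencies. The sum of $w_q$ over a progression in $[P,2P)$ with a given difference at most $K$ equals its length times the mean of $w_q$, up to an error. The maximum of this error over such progressions has sum $O(XP^2/\sqrt K)$ over $q$. Thus, for an upper bound and up to a negligible error, we may replace $w_q$ by $1$. By positivity, we may then let $q$ run over all integers in $[P,2P)$ and replace $1/pq$ by $1/P^2$.

\medskip
\emph{Local factors.} Fix two tuples $\mathbf b,\tilde{\mathbf b}$ and two histories. Up to $O(N^{-1/3})$, the average over $(p,q)$ is the relative area of the polygon times four kinds of local means, which involve disjoint sets of primes.

(1) The mean at the active moduli has absolute value at most $1$, and depends only on the active moduli.

(2) Let $\pi$ divide an entry of some $\mathbf u$. All its occurrences are at nodes of one height, and the map from $(p,q)$ to the giants at such a node is invertible modulo $\pi$. So each occurrence imposes a nontrivial homogeneous linear condition on $(p,q)$. The density is $1/\pi$ if these conditions are proportional, and $1/\pi^2$ otherwise.

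The two histories have at most $n:=2^{i+1}jn_0$ places for such primes. Each place is empty, repeats an earlier prime, or holds a new one. Therefore
\begin{equation}\label{eq:usum}
\sum_{\text{all tuples }\mathbf u}\ \prod_{\text{distinct }\pi}\frac1\pi\le(1+n+L)^n\le\exp(O(2^i\ell)).
\end{equation}

(3) Let $d$ be passive at the node $w$. At each ancestor of $w$, it divides the one of $n,n'$ on the side of $w$ and is coprime to the small moduli of the other side. So by \eqref{eq:pivot} the giants at $w$ are uniformly distributed modulo $d$. Each history contributes $g_d(y)\overline{g_d(y')}$, where, in terms of the list and the frequencies at $w$,
\begin{equation}\label{eq:yy}
y-y'=\frac t{M/d}\qquad\text{and}\qquad\frac y{y'}=\frac{sn'}{s'n}.
\end{equation}
These determine the product and the ratio of the giants at $w$. So each $(y,y')$ arises at most four times, and by Cauchy--Schwarz the local mean has absolute value at most $4$.

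(4) The density at the primes dividing $R$ depends only on the frequencies and on the small moduli modulo $R^2$.

\medskip
Call $\mathbf b,\tilde{\mathbf b}$ \emph{close} if they have the same product below each node of height $2$; for $i\le2$ all pairs are close. This is an equivalence relation, with classes of size $\exp(O(2^i\ell))$.

\medskip
\emph{Close pairs.} By Cauchy--Schwarz within each class, it suffices to treat $\mathbf b=\tilde{\mathbf b}$. By (1)--(3), it remains to sum the density (4) over $\mathbf b$ and the frequencies.

The weights $1/b$ are dominated by the law under which the bulk moduli are independent uniform units modulo $R^2$. Reveal their products over subtrees from the root downwards. At a node with frequency $t$, whose children have frequencies $s,s'$, the giants are then known, and the left product $b_0$ is a uniform unit.

The conditions $(qq',t)=1$ and $t\mid sn'-s'n$ force $(s,t)=(s',t)=:f$, and prescribe $b_0^2$ modulo $t_0:=|t|/f$. Together with the second history, they hold with probability at most $\varrho([t_0,\tilde t_0])$, where $\varrho(n):=2^{\omega(n)+1}/\varphi(n)$.

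Let $Z_i$ be the sum, over both systems of frequencies, of the product of these bounds times $\tau(t)\tau(\tilde t)$. Here $t,\tilde t$ are the two root frequencies, now allowed to differ, and $\tau$ counts divisors. We have
$$
\sum_{f\mid(s,s')}\tau(f)\le\tau(s)\tau(s'),\qquad\sum_{t_0,\tilde t_0\le T_j}\tau(t_0)\tau(\tilde t_0)\varrho([t_0,\tilde t_0])\ll(\log T_j)^{O(1)}.
$$
Hence $Z_i\le XZ_{i-1}^2$. Since $Z_1\le e^{22\lambda}$, we get $Z_i\le\exp(O(2^i\lambda))$, as required.

\medskip
\emph{The other pairs.} We show that their total is negligible. Label the prime factors of $b$, and fix the two ways of distributing the labels among the leaves; there are tamely many choices.

There are a node $w$ of height at least $2$ and two bulk primes $x,x'$ with the following property. In the first distribution they lie below different children of $w$. In the second they lie in one subtree which is either a child of $w$ or disjoint from $w$.

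Indeed, take a highest node at which the two splittings differ. Its height is at least $3$. If the two unordered splittings differ, some part of the second meets both parts of the first, and this node works. Otherwise the two parts are swapped, and its left child works.

Choose a passive modulus $d$ at $w$. Fix every variable except $x,x',d$, and restrict $x,x'$ to a dyadic box containing an admissible pair. By \eqref{eq:usum}, the fixed variables have tame total weight once the density (2) is divided by $\prod1/\pi$. So it suffices to show that the sum over $x,x',d$ is negligible.

The proportionality conditions in (2) are the vanishing modulo $\pi$ of polynomials of degree $O(j)$ in $x,x'$. Each vanishes either identically or on a negligible part of the box. Thus, for each $d$, we may treat (2) as constant.

All the ratios $sn'/(tuq')$ and $s'n/(tuq)$ in \eqref{eq:pivot} are tame, by (c). So a relative change of $1/E(\alpha)$ in $x,x'$ moves every pivot by a negligible multiple of $P$. Since the pivots are homogeneous in $(p,q)$, the area changes negligibly.

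The sum therefore has the form
\begin{equation}\label{eq:bil}
\sum_{x,x'}\frac{a(x,x')}{xx'}\sum_d\frac1d\,\mathcal A_d(x,x')\,\Pi_d(x,x')\,\Gamma_d(x,x').
\end{equation}
Here $|a|\le1$, and $\mathcal A_d$ is the slowly varying area. The factor $\Pi_d$ is tame, and has a fixed period at most $E(22\alpha)$ which is coprime to $d$. Lastly, $\Gamma_d$ is the mean (3) at $d$. The means (3) are extended by $0$ to nonunits.

We claim that $\Gamma_d$ has mean $O(\eps)$ modulo $d$. Replace $(x,x')$ by $(vx,x'/v)$, with $v$ a unit. By the choice of $w$, this preserves the factor from the second history. In the first history it preserves the giants at $w$ and the difference $y-y'=:h$, and it multiplies $y/y'$ by $v^{-2}$. Averaging over $v$ turns $g_d(y)\overline{g_d(y')}$ into
$$
\frac d{\varphi(d)}\sum_{\chi^2=1}\pm\,\E_z(\chi g_d)(z+h)\overline{(\chi g_d)(z)} .
$$
By Parseval's identity and \eqref{eq:unif}, this has root mean square $O(\eps)$ in $h$. When the giants are uniform units, so is $h$, by \eqref{eq:yy}. The claim follows by Cauchy--Schwarz.

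Apply Cauchy--Schwarz in $x,x'$ to \eqref{eq:bil}, extend them to all integers of the box, and expand the square into a sum over $d,\tilde d$. The pairs with $(d,\tilde d)>1$ have negligible mass. For the others, cut the box into boxes of relative side $1/E(\alpha)$. Their sides are at least $E(29\alpha)$, far above the periods. By the Chinese remainder theorem and the claim, the sum is negligible.
\end{proof}

\begin{prop}\label{prop:tree}
Let $F$ be the product of the tests of a configuration. Then $|F(x)|\ge e^{-\lambda}$ for fewer than $e^{-\lambda}\sqrt N$ integers $x\in[-N,N]$.
\end{prop}

\begin{proof}
Fix an even Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\widehat\psi$ supported in $(-1,1)$. If the claim fails, then $\sum_x\psi(x/N)|F(x)|^2\ge e^{-3\lambda}\sqrt N$.

Expand the square and apply Poisson summation. The moduli $n,n'$ of $F$ have size $\sqrt Ne^{5\lambda+O(\ell)}$, so equal frequencies contribute $O(e^{-4\lambda}\sqrt N)$. If $(n,n')>1$, then $[n,n']<N$, and distinct frequencies contribute nothing. Coprime $n,n'$ form a list of level $1$, and these contribute
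$$
\sqrt N\sum_{0<|s|\le e^{11\lambda}}\ \sum_{\rm lists}\frac1M\Big(\frac NM\Big)^{1/2}\widehat\psi\Big(\frac{sN}M\Big)\prod_mg_m[s].
$$
By Mellin inversion, $(N/M)^{1/2}\widehat\psi(sN/M)$ is an integral of imaginary powers of $M$ against a measure of bounded total variation. Choose the best $s=s_1$ and the best power, and absorb the latter into the $g_m$. Put
$$
S_i:=\sum_{\text{lists of level }i}\frac1M\sum_tW_i\prod_{m\text{ giant or active}}g_m[t].
$$
We have shown that $|S_1|\ge e^{-15\lambda}$.

\medskip
\emph{The transfer.} Consider $S_{i-1}$. Let $\mathbf d$ and $\mathbf u$ be the tuples of $D_i$-moduli and $U_i$-moduli, with products $d$ and $u$. Put $m:=pu$, where $p$ is the first giant, and write $M=dmn$. By (c),
$$
\log(n/m)=2^{i-1}(\Delta+O(\ell)).
$$
The factors attached to $p$ and $\mathbf u$ form a function $G$ of $y:=s/n\bmod m$, of norm at most $1$, where $s$ is the frequency. Hence
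$$
S_{i-1}=\sum_{\mathbf d}\frac1d\sum_{p,\mathbf u}\frac1m\sum_{y\bmod m}G(y)J(y).
$$
Here $J(y)$ is the sum of the remaining factors, with weight $1/n$, subject to $(n,m)=1$ and $s\equiv yn\pmod m$. The moduli of each test have mass at most $1$. So Cauchy--Schwarz gives
$$
|S_{i-1}|^2\le\sum_{\mathbf d}\frac1d\sum_{p,\mathbf u}\sum_y|J(y)|^2,
$$
where we may let $p$ run over all integers in $[P,2P)$.

The terms of the expanded square satisfy $sn'-s'n=tm$ with $|t|\le T_i$. Suppose that $t\ne0$. A common prime factor of $n$ and $n'$ would divide $t$, so $(n,n')=1$. Conversely, $(n,n')=1$ implies $(nn',m)=1$. Moreover,
$$
s/m\equiv t/n'\pmod n\qquad\text{and}\qquad-s'/m\equiv t/n\pmod{n'} .
$$
By \eqref{eq:W}, these terms add up to exactly $S_i$, with the functions on the right-hand side of the tree reflected and conjugated.

If $t=0$, then $n=n'$ and $s=s'$. Given $n$, its entries outside the bulk can be chosen in $\exp(O(2^i\ell))$ ways. By Cauchy--Schwarz and Lemma \ref{lem:moment}, these terms contribute at most
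$$
\max(m/n)\exp(O(2^i\ell))\,\mathcal N_{i-1}\le\exp(-2^{i-2}\Delta).
$$
Since $\lambda=o(\Delta)$, induction gives $|S_i|\ge2\exp(-10\cdot2^i\lambda)$ for all $i\le j$.

\medskip
\emph{Conclusion.} We have $S_j=\sum M^{-1}\sum_tg_p[t]g_q[t]V_j$, where the bulk enters the outer sum only through its product $b$. The integers $q\in[P,2P)$ are distinct modulo $p$, so $\sum_q|g_p[t]|^2/q\le2$. Also $b$ is squarefree and has at least $2^j\ell$ prime factors, from a set of mass at most $L$. By Cauchy--Schwarz,
$$
|S_j|^2\ll\mathcal N_jT_j\sum_{n\ge2^j\ell}\frac{L^n}{n!}\le\exp\big(O(2^j\Delta)-2^j\ell j\log2\big).
$$
Since $\Delta=o(\ell j)$, this contradicts the lower bound.
\end{proof}

\begin{lem}\label{lem:structured}
Let $\gamma\in\{\alpha,20\alpha\}$, and let $A'\subseteq A$ with $|A'|\ge|A|/X$. Then there is a window $\cS\subseteq[X^\gamma,X^{\gamma+o(1)}]$ such that $\Theta_\cS^{\rm str}\ge\delta/16$ on at least $|A'|/L$ elements of $A'$.
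\end{lem}

\begin{proof}
Since $\kappa^j=X^{o(1)}$, this range contains disjoint full windows $\cS_2,\dots,\cS_j$. If the claim fails, then all the $\Theta_{\cS_i}^{\rm un}$ are at least $\delta/16$ on half of $A'$. We build a configuration contradicting Proposition \ref{prop:tree}.

Apply Lemma \ref{lem:colour} with $2\ell$ colours. Take $\Theta^{\rm un}_{\cS_i}$ as $D_i$. As the bulk, take the product of $\ell$ differently coloured copies of the test of the full window starting at $\lceil X^{30\alpha}\rceil$. By the pigeonhole principle, restrict each of these $j$ tests to a dyadic interval. Each restriction costs a factor $O(X)$ in the values and in the number of points, and fixes $\sigma_i$ or $\beta$.

Solve the equations in (c), without error terms, for $\upsilon_j,\dots,\upsilon_2$ and then for $\log P$. Each $\upsilon_i$ is $X^{30\alpha+o(1)}$. Apply Lemma \ref{lem:tune} to these targets, and pass to a subset on which the lists are the same. Give each piece a fresh colour, and multiply the pieces of each list to get $U_i$ and the giant test.

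Divide every factor by $H$, so that $\|g_m\|_2\le1$. The total loss is $H^{O(\ell)}X^{O(jn_0)}=e^{o(\lambda)}$. Thus the product of all the tests is at least $e^{-o(\lambda)}$ in absolute value on a set of at least $e^{-o(\lambda)}\sqrt N$ points.

It remains to arrange (d). Write the giant test as $F_1\cdots F_n$, with $n\le n_0$. Let $F_i^\circ$ keep the coefficients of $F_i$ with $|g_m(y)|>\sqrt m/K$, and write $F_1^\circ\cdots F_n^\circ=\sum_\xi h(\xi)e(\xi x)$. The $\xi$ have denominators at most $\sqrt N$, and
$$
\sum|h|\le(2K)^n,\qquad\sum|h|^2\le K/\sqrt N .
$$

Suppose that this product is at least half the giant test in absolute value on a set $A''$ containing half of our points. H\"older's inequality and the large sieve give
$$
e^{-\lambda}|A''|^4\ll\Big(\sum|h|\Big)^2\Big(\sum|h|^2\Big)\,N\cdot\#\{a_1+a_2=a_3+a_4\text{ in }A''\}.
$$
Here we applied the large sieve to the square of an exponential sum over $A''$ with unimodular coefficients. Since $K^{O(n_0)}<E(41\alpha)$, this contradicts Lemma \ref{lem:energy}.

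So, at the cost of a factor $O(n_0)$, we may replace the giant test by one of the terms $F_1^\circ\cdots F_{i-1}^\circ(F_i-F_i^\circ)F_{i+1}\cdots F_n$, which satisfies (d). Restricting it and the $U_i$ to dyadic intervals completes the configuration.
\end{proof}

Put $R_*:=E(1-\alpha/2)$. A \emph{quadratic set} is a set of integers of the form $(u+Dw^2)/v$ with $w\in\N$, where $u,v,D$ are fixed, $(u,v)=1$, $1\le v\le R_*$, $|u|\le NR_*$, and $D\ne0$ is squarefree.

\begin{prop}\label{prop:quadratic}
Every $A'\subseteq A$ with $|A'|\ge|A|/L$ contains a quadratic set with at least $\sqrt N/R_*$ elements.
\end{prop}

\begin{proof}
\emph{An amplifier.} Apply Lemma \ref{lem:structured} with $\gamma=\alpha$ to get $A_1\subseteq A'$, and put $\phi_m:=mf_m^{\rm str}$. By Lemma \ref{lem:refined}(i), the density of $A_1$ modulo $m$ has norm at most $H$.

By Weil's bound, only the quadruples of translates which pair off modulo each prime of $m$ contribute non-negligibly to $\E\phi_m^4$. Hence $\E\phi_m^4\le9(5H)^2+o(1)$, and $\|\phi_m\|_4\le H$. It follows that the $m$ with $\E_{A_1}\phi_m\ge L^{-3}$ have mass at least $H^{-3}$. So they include $n:=\lfloor X^{1-10\alpha}\rfloor$ pairwise coprime moduli $m_1,\dots,m_n$.

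Truncate each $\phi_{m_i}$ at height $H^4$, project it back onto the primitive frequencies, and divide by $4H^4$. The first two operations move it by at most $H^{-2}$ in norm. With $\eta:=H^{-5}$, we get real functions $\phi_i$ modulo $m_i$, with primitive frequencies only, such that $|\phi_i|\le1$ and $\E_{A_1}\phi_i\ge8\eta$. Put
$$
\Phi:=\prod_{i\le n}(1+\eta\phi_i),\qquad V:=e^{\eta^2n},\qquad W:=\prod_{i\le n}m_i .
$$
We have $\sum\phi_i\ge4\eta n$, and hence $\Phi\ge V^3$, on a set $A_2\subseteq A_1$ with $|A_2|\ge4\eta|A_1|\ge|A|/X$. We use the scales
$$
U:=E(1-19\alpha),\quad V=E(1-10\alpha+o(1)),\quad W=E(1-9\alpha+o(1)),\quad S:=E(1-8\alpha).
$$

\medskip
\emph{Biased primes.} Apply Lemma \ref{lem:structured} to $A_2$ with $\gamma=20\alpha$, and average over the resulting subset. Write the moduli as $pq$, with $q$ prime and $p$ either $1$ or a smaller prime. For some $p$, the function $\sum_qq^{-1}\phi_{pq}$ has mean at least $L^{-2}$, and it is bounded by $\eps^{-2}$. So it has mean at least $L^{-2}/2$ on the part $A_3$ lying in some class modulo $p$ of relative size at least $\eps^3/p$.

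The translates of $\chi_p$ are constant on $A_3$. Hence there are a set $\cD$ of at least $\eps^3Q$ primes in some $[Q,2Q)$, residues $t_q$ and signs $\gamma_q$ with
\begin{equation}\label{eq:bias}
\E_{a\in A_3}\gamma_q\chi_q(a-t_q)\ge\eps^3\qquad(q\in\cD).
\end{equation}
Here $Q=E(20\alpha+o(1))$ and $|A_3|\ge\sqrt N/E(21\alpha)$.

Let $J$ be the least even integer with $Q^J\ge NS$. Put $F(x):=\E_{q\in\cD}\gamma_q\chi_q(x-t_q)$. By Hoeffding's inequality, $\cD$ splits into $J$ nearly equal classes $\cD_i$ whose averages $F_i$ are within $\eps^{-3}Q^{-1/2}$ of $F$ on $[-N^2,N^2]$. On this range $\prod_iF_i\ge-U/\sqrt{NS}$. Also $\prod_iF_i\ge1/U$ on a proportion at least $\eps^3/2$ of $A_3$.

Choose $q_i\in\cD_i$ independently and uniformly. Put $M:=\prod q_i$, and let $t\in[0,M)$ be congruent to $t_{q_i}$ modulo each $q_i$. With $\psi$ as before, we obtain
\begin{equation}\label{eq:amp}
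\E_M|\Sigma_M|\ge V^3/U^3,\qquad\text{where}\quad\Sigma_M:=N^{-1/2}\sum_x\psi(x/N)\Phi(x)\chi_M(x-t).
\end{equation}

\medskip
\emph{Poisson summation.} Let $l$ run over the products of subsets of the $m_i$, and let $|l|$ be the size of the subset. Write $\prod_{m_i\mid l}\phi_i(x)=l^{-1/2}\sum_yh_l(y)e(xy/l)$. Put $Z:=M/N\in[S,SW]$ and $\theta:=t/M$. Then $|\Sigma_M|=|\sum_s\chi_M(s)a(s)|$, where
$$
a(s):=\sum_l\frac{\eta^{|l|}\chi_M(l)}{\sqrt{Zl}}\,\widehat\psi\Big(\frac s{Zl}\Big)h_l(s\overline M)\,e\Big(\frac{st\overline M-s\theta}l\Big)
$$
and $\overline M$ is the inverse of $M$ modulo $W$. Only $0<|s|\le SW^2$ contribute. We claim that
\begin{equation}\label{eq:gram}
\sum_s|a(fs)|^2\ll V/f\qquad(1\le f\le S/W^2).
\end{equation}

To see this, expand the square. The Fourier coefficients of $s\mapsto h_l(fs\overline M)\overline{h_{l'}(fs\overline M)}$ are at most $\prod m_i^{-1/2}$, where the product is over the $m_i$ dividing exactly one of $l,l'$. The other factors are a linear phase and a weight of bounded variation, supported on $|s|\le Z\min(l,l')/f$. So the sum is
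$$
\ll f^{-1}\prod_i(1+\eta^2+2\eta m_i^{-1/2})\ll V/f .
$$

Write $s=\pm s_0w^2$ with $s_0$ squarefree. Split $\sum_s\chi_M(s)a(s)$ into $\Sigma'$, where $w\le\sqrt S/W^4$, and the rest $\Sigma''$.

\medskip
\emph{Small square factors.} Put $h:=\lceil X^{3\alpha}\rceil$. Every squarefree $s_0$ has a divisor $f\le\sqrt{s_0}$ with $\omega(s_0)\le2\omega(f)+1$. In $\Sigma'$ we have $fw^2\le S/W^3$, so \eqref{eq:gram} gives
$$
\sum_{s_0}(2h)^{\omega(s_0)}|a(\pm s_0w^2)|^2\ll\frac{hV}{w^2}\prod_{p\le S}\Big(1+\frac{4h^2}p\Big)=o\Big(\frac{V^2}{w^2}\Big).
$$

For the moment, freeze the array $a$. The law of $M$ is at most $U$ times the uniform law on the odd integers up to $(2Q)^J$. Expand the $2h$-th moment over the latter. Nonsquare products contribute $N^{-1+o(1)}$, since $S^h=N^{o(1)}$. Square products are bounded by \ref{F:B}. Thus
$$
\E_M\Big|\sum_{s_0}\chi_M(s_0)a(\pm s_0w^2)\Big|^{2h}\le U\big((V/w)^{2h}+N^{-1/2}\big).
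$$
By the inequalities of Minkowski and Markov, $|\Sigma'|\le V^2$ outside an event of probability at most $V^{-h}$.

The actual array depends on $M$ only through $\theta$, $Z$, the residues of $M$ and $t$ modulo $W$, and the signs $\chi_M(m_i)$. Rounding $\theta$ and $Z$ to multiples of $S^{-10}$ changes $\Sigma'$ by $o(1)$ and leaves $S^{O(1)}$ arrays. Always $|\Sigma'|\le S^{O(1)}$, and $V^h$ exceeds every fixed power of $S$. Hence $\E_M|\Sigma'|\le2V^2$.

\medskip
\emph{A common centre.} By \eqref{eq:amp}, $\E_M|\Sigma''|\ge2$. In $\Sigma''$ we have $s_0\le W^{10}$ and $w\le W\sqrt S$, so trivially $|\Sigma''|\le W^{O(1)}$. Therefore $|\Sigma''|\ge1$ with probability at least $W^{-O(1)}$.

For such an $M$, expand $\chi_M(w^2)=\mathbf 1_{(w,M)=1}$ by inclusion--exclusion over the $2^J\le W$ divisors $f$ of $M$. Fix the sign, $s_0$, $l$, $f$ and the class of $w/f$ modulo $W$, and remove $\widehat\psi$ by partial summation. Some resulting Weyl sum, with leading coefficient $\pm s_0f^2W^2\theta/l$, has size at least $\sqrt S\,W^{-O(1)}$. This forces $f\le W^{O(1)}$. By \ref{F:W}, there is a constant $C_1$ such that
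$$
vt\equiv u\pmod M\qquad\text{for some }1\le v\le W^{C_1},\ |u|\le NW^{C_1}.
$$

Let $J'$ be least with $Q^{J'}>2NW^{C_1}$. Fix $v$ and $q_1,\dots,q_{J'}$ so that this congruence is soluble with conditional probability at least $W^{-O(1)}$. These choices determine $u$. Since $J-J'\gg\log S/\log Q$, one of the remaining classes contains a set $\cD^*$ of primes with $vt_q\equiv u\pmod q$ and
$$
|\cD^*|\ge|\cD_i|\,W^{-O(1/(J-J'))}\ge Q^{1-X^{-\alpha+o(1)}}.
$$
Remove from $\cD^*$ the prime factors of $v$, and then put $u/v$ in lowest terms.

\medskip
\emph{Conclusion.} For $a\ne u/v$, write $va-u=Dw^2$ with $D$ squarefree. By \eqref{eq:bias}, for a proportion at least $\eps^3/4$ of the $a\in A_3$ we have
\begin{equation}\label{eq:kernel}
\E_{q\in\cD^*}\gamma_q\chi_q(v)\chi_q(D)\ge\eps^3/4 .
\end{equation}

Put $r:=\lceil4X/\log Q\rceil$ and $Y:=(2Q)^r\ge N^4$. For distinct squarefree $D,D'$, the sum of $\chi_m(DD')$ over the odd $m\le Y$ is $O(|DD'|)$. By duality,
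$$
\sum_{\substack{|D|\le N^{1.1}\\ D\text{ squarefree}}}\Big|\sum_{m\le Y\text{ odd}}b_m\chi_m(D)\Big|^2\ll Y\sum_m|b_m|^2 .
$$
Apply this to the $r$-th power of the left side of \eqref{eq:kernel}. The number of $D$ satisfying \eqref{eq:kernel} is
$$
\ll(4/\eps^3)^{2r}\,r!\,(2Q/|\cD^*|)^r\le E(1-\alpha+o(1)).
$$
So one value of $D$ is shared by at least $\sqrt N/R_*$ elements of $A_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:quadratic} repeatedly, each time removing all remaining elements with the parameters $(u,v,D)$ just found. This partitions all but a proportion $o(1)$ of $A$ into quadratic sets $A_i$ with distinct parameters and $|A_i|\ge\sqrt N/R_*$. Partition $B$ into sets $B_{i'}$ in the same way.

In $A_i$, the variable $w$ lies in an interval of length at most $\sqrt{2Nv/|D|}$, and in at most $2^{\omega(v)+1}$ classes modulo $v$. Hence
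\begin{equation}\label{eq:qsize}
|D|\le R_*^4\qquad\text{and}\qquad|A_i|\ll\sqrt{N/|D|}.
\end{equation}

Fix $A_i$ and $B_{i'}$, with parameters $(u,v,D)$ and $(u',v',D')$. Then
$$
vv'(a-b)=v'Dw^2-vD'w'^2+(uv'-u'v).
$$
Consider the primes in $[R_*^{20},N^{1/10}]$, omitting the divisors of $uv'-u'v$ if this number is nonzero. Let $\varrho(m)$ be the density of zeros of the right side modulo $m$. If $u/v\ne u'/v'$, then $\varrho(p)=1/p+O(p^{-2})$. Otherwise $\varrho(p)=(1+\chi_p(DD'))/p+O(p^{-2})$.

Let $\rho_m,\rho'_m$ be the densities of $w,w'$, where $m$ is a product of one or two of these primes. The large sieve gives $\sum_m\|\rho_m^*\|_2^2\ll R_*^2$, so $\sum_m\|\rho_m-1\|_2^2/m$ is negligible. The same holds for $\rho'_m$.

For fixed $w$ there are at most four zeros $w'$ modulo $m$, and conversely. Therefore
$$
|\Pr(m\mid a-b)-\varrho(m)|\le\frac4m\big(\|\rho_m-1\|_2+\|\rho'_m-1\|_2+\|\rho_m-1\|_2\|\rho'_m-1\|_2\big),
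$$
and these errors have negligible sum. So the number of our primes dividing $a-b$ has mean $\Lambda+o(1)$ and variance at most $\Lambda+o(1)$, where $\Lambda:=\sum_p\varrho(p)$.

By \ref{F:P} with $Q=4R_*^8$, we have $\Lambda\gg L$, unless $u/v=u'/v'$ and $DD'$ induces the exceptional character. Outside this case, Chebyshev's inequality shows that the edges form a proportion $O(1/L)$ of $A_i\times B_{i'}$.

The exceptional pairs $(i,i')$ form a matching, since the parameters are distinct. If $q_*$ is the exceptional conductor, \eqref{eq:qsize} gives $|A_i||B_{i'}|\ll N/\sqrt{q_*}$ for each of them. By Cauchy--Schwarz, they contain
$$
\ll N^{1/2}q_*^{-1/4}\sqrt{|A||B|}
$$
pairs in total. This is $o(|A||B|)$, because $q_*$ exceeds every fixed power of $X$.

Thus there are only $o(|A||B|)$ edges, which is the desired contradiction.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{thm:l1}]
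We pass from finite to infinite sets as in \cite[Theorem 3.1]{HY}.

Suppose first that $B$ is finite, with diameter $d$. By Brun's sieve, all but $o(\pi(x))$ primes up to $x-d$ are at distance more than $2d$ from every other prime. If such a prime equals $a+b$, choose $b'\in B\setminus\{b\}$. The numbers $a+b'$ so obtained are distinct, at most $x$, and not prime. Hence
\begin{equation}\label{eq:finite}
|((A+B)\bigtriangleup\PP)(x)|\ge(1-o(1))\pi(x),
\end{equation}
which implies the claim. The case of finite $A$ is symmetric.

Now let $A$ and $B$ be infinite, and fix an integer $t\ge2$. We need only consider those $x$ for which the sum in the statement is at most $\pi(x)$. Then at most $2\pi(x)$ pairs satisfy $a+b\le x$.

The rectangles $A(ix/t)\times B((t-i)x/t)$, for $1\le i<t$, cover all pairs with $a+b\le(1-1/t)x$, and each has at most $2\pi(x)$ elements. Each contains $o(\pi(x))$ pairs with prime sum. This is trivial if it has fewer than $x/(\log x)^2$ elements, and follows from Theorem \ref{thm:main} otherwise. So $r$ vanishes at $(1-1/t-o(1))\pi(x)$ or more primes up to $x$. Let $t\to\infty$.
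\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{cor:ideal}]
By \eqref{eq:finite}, both sets are infinite. At least $(1-o(1))\pi(x)$ pairs in $A(x)\times B(x)$ have prime sum. By Theorem \ref{thm:main}, these pairs form a proportion $o(1)$ of $A(x)\times B(x)$.
\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{cor:almost}]
Suppose that $A,B$ are infinite and $(A+B)\bigtriangleup S$ is finite. Then $\omega(a+b)$ is bounded outside finitely many pairs, and $|A(x)||B(x)|\ge|S(x)|-O(1)$. This contradicts Theorem \ref{thm:main}.

For the last assertion, it remains to exclude a finite summand, say of diameter $d$. By the Chinese remainder theorem and Dirichlet's theorem, there are infinitely many primes $p$ such that $\omega(2^{k-1}p+h)>k$ whenever $0<|h|\le d$. On the other hand, every element of the sumset would have another one within distance $d$.
\end{proof}

\end{document}
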